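\documentclass[12pt]{article}

\usepackage{amssymb,amsthm,amsmath}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}

\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\Gad}{\mathbf{G}_{\rm ad}}
\newcommand{\Tad}{\mathbf{T}_{\rm ad}}
\newcommand{\kb}{\overline{k}}
\newcommand{\Pb}{\overline{\Pi}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Gal}{Gal}
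\DeclareMathOperator{\Br}{Br}

\title{Alternating and Lie type covers of the affine line over a finite field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Over every finite field of characteristic $p$, we prove Abhyankar's Affine Arithmetical Conjecture for each cyclic-by-quasi-$p$ group whose quasi-$p$ part has composition factors of the following kinds: cyclic of order $p$, of Lie type in characteristic $p$, or alternating of degree $n\geq p$ with $n\neq 6$. We also prove the conjecture for all alternating groups in characteristic $2$, which was the last open case for the symmetric and alternating groups, and for all almost simple groups of Lie type in characteristic $p$.\\
2020 MSC: 11G20, 12F12 and 14H30.
\end{abstract}

\section{Introduction}

Let $k=\F_q$ be a finite field of characteristic $p$, and let $Y\to\A^1_k$ be a connected \'etale Galois cover with group $G$. Write $p(G)$ for the subgroup generated by the $p$-subgroups of $G$; the group $G$ is {\it quasi-$p$} when $G=p(G)$. The affine line over $\kb$ has no nontrivial tame covers, so the geometric monodromy group of $Y$ is quasi-$p$. The quotient of $G$ by this subgroup is the Galois group of an extension of finite fields. Hence $G/p(G)$ is cyclic, in which case $G$ is called {\it cyclic-by-quasi-$p$}.

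Over $\kb$, every quasi-$p$ group occurs. This is the case of the affine line in Abhyankar's conjecture of 1957 \cite{Ab57}, a theorem of Raynaud \cite{Ray} which Harbater \cite{Har} extended to all affine curves. The proofs give no control on the field of definition. Abhyankar later predicted that no extension of $k$ is needed.

\begin{conjecture}[Affine Arithmetical Conjecture] \cite[Section 16]{Ab01}, \cite[Conj.\ 1.9]{BEF} \label{AAC}
Every cyclic-by-quasi-$p$ group is the Galois group of a connected \'etale cover of $\A^1_{\F_q}$, for every power $q$ of $p$.
\end{conjecture}

A survey can be found in \cite[Section 5]{HOPS}. Most of the evidence consists of equations for particular groups, beginning with those in \cite{Ab92,AOS}. For $p$ odd, the conjecture holds for $A_n$ and $S_n$ by work of Bary-Soroker, Entin and Fehm \cite{BEF} and of Entin and Pirani \cite{EP}. For $p=2$, it is known for $S_n$. It is known for $A_n$ when $\F_4\subset\F_q$, and when $10\neq n\geq 8$ and $n\equiv 0,1,2,6,7 \bmod 8$. The general case of $A_n$ in characteristic $2$ is listed as open in \cite[Section 1]{EP}.

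Nori \cite{Nori} used the Lang isogeny to obtain the groups $\bG(\F_{p^f})$, for $\bG$ semisimple and simply connected, over fields containing $\F_{p^f}$. Albert and Maier \cite{AM} found additive polynomials for most finite groups of Lie type, and Stichel \cite{Sti} realized most of these groups over $\F_p(T)$ by restriction of scalars.

In this paper, we treat arbitrary extensions built from such groups. As a consequence of Theorem \ref{main}, we obtain:

\begin{theorem}\label{Tintro}
Let $G$ be cyclic-by-quasi-$p$. Suppose each composition factor of $p(G)$ is cyclic of order $p$, or a simple group of Lie type in characteristic $p$, or an alternating group $A_n$ with $n\geq\max(5,p)$ and $n\neq 6$. Then Conjecture \ref{AAC} is true for $G$. Moreover, the cover can be chosen to have geometric monodromy group $p(G)$.
\end{theorem}

The Suzuki and Ree groups are included; see Section \ref{SLie} for the conventions. There is no hypothesis relating $q$ to the fields over which the groups of Lie type are defined, and the extensions need not split.

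Theorem \ref{main} also allows some factors $A_6$ and some abelian factors of order prime to $p$. This leads to the next statement, proved in Corollaries \ref{Calt} and \ref{Clie}.

\begin{corollary}\label{Cintro}
Conjecture \ref{AAC} is true for the alternating and symmetric groups in every characteristic, and for the almost simple groups whose socle is of Lie type in characteristic $p$. In particular, for every $n\geq 5$, the affine line over $\F_2$ has a geometrically connected \'etale $A_n$-Galois cover.
\end{corollary}

The proof enlarges the Galois group one normal subgroup at a time. Over $\kb$, embedding problems with quasi-$p$ kernel can be solved without new branch points, by a patching theorem of Pop \cite{Pop}. If new branch points are permitted, then alternating kernels can be handled by Matzat's method of GAR-realizations \cite[Chapter IV]{MM}, using results of Brink \cite{Brink} and S.\ Fried \cite{Fried}. We follow Matzat's reduction to the automorphism group of the kernel, but we must avoid both new constants and new branch points.

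For alternating kernels, we construct an \'etale $A_n$-cover of the $y$-line over $\F_p$ on which the involution $y\mapsto 1-y$ lifts to an odd permutation. When $p=2$, this depends on a Newton polygon computation of the wild inertia. For kernels of Lie type, we twist the Lang isegeny and remove the ramification by strong approximation.

The full conjecture remains open. The methods here do not reach sporadic groups, groups of Lie type in other characteristics, or general non-split extensions by abelian groups of order prime to $p$.

\section{Background}

Throughout, $k=\F_q$ and $K=k(T)$. For a closed point $x$ of $\A^1_k$, let $K_x$, $\CO_x$ and $\kappa(x)$ be the completion, its valuation ring and its residue field. Let $\Pi=\pi_1(\A^1_k)$ and $\Pb=\pi_1(\A^1_{\kb})$.

\subsection{Realizations}

\begin{definition}
A {\it realization} of a finite group $H$ is a continuous surjection $\alpha:\Pi\to H$ such that $\alpha(\Pb)=p(H)$.
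\end{definition}

A nonconstant polynomial $u\in k[T]$ induces an endomorphism of $\Pi$, defined up to conjugacy and compatible with the projection to $\Gal(\kb/k)$. Its composition with $\alpha$ is the {\it pullback} $u^*\alpha$.

We will twice use Jordan's remark that a subgroup of a finite group which meets every conjugacy class is the whole group.

\subsection{Ramification and cohomology}\label{Scoh}

The following facts can be found in \cite[IV]{SerreLF} and \cite[Chapters 1 and 2]{Katz}. An element $\sigma$ of a wild inertia group satisfies $|\sigma(z)-z|<|z|$ for all $z\neq 0$. The upper jumps of a quotient of a Galois cover are among the upper jumps of the cover. If $p\nmid d$, then pullback by $T^d$ multiplies the positive upper jumps at $\infty$ by $d$; see also \cite[Lemma 4.1]{MP}.

Let $M$ be a finite $\Pi$-module, viewed as an \'etale sheaf. Then $H^1(\Pi,M)=H^1(\A^1_k,M)$, and $H^2(\Pi,M)$ injects into $H^2(\A^1_k,M)$. The groups $H^i(\A^1_{\kb},M)$ vanish for $i\geq 2$, and $k$ has cohomological dimension $1$. Thus $H^3(\A^1_k,M)=0$, and every Frobenius-invariant class in $H^1(\Pb,M)$ extends to $\Pi$.

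If $M$ is an $\F_\ell[\Pb]$-module with $\ell\neq p$, whose breaks at $\infty$ are $\lambda_1,\dots,\lambda_{\dim M}$, then the Grothendieck-Ogg-Shafarevich formula gives
\begin{equation}\label{GOS}
\dim H^1(\A^1_{\kb},M)\geq\sum_i(\lambda_i-1).
\end{equation}

\subsection{Symmetric and alternating groups}

A primitive subgroup of $S_n$ which contains a transposition equals $S_n$ \cite[Thm.\ 13.3]{Wie}. By L\"uroth's theorem, the geometric monodromy group of a separable rational function is primitive if and only if the function is not a composition of two rational functions over $\kb$ of degree at least $2$. If $n\geq5$ and $n\neq 6$, then $\Aut(A_n^r)=S_n\wr S_r$.

In characteristic $2$, the sign character can be found from a discriminant in characteristic $0$, as in the theorem of Stickelberger and Swan \cite{Swan}.

\begin{lemma}\label{Lswan}
Suppose $f\in\ZZ[t][x]$ is monic with discriminant $1+4B$, where $B\in\ZZ[t]$. Then the reduction of $f$ defines an \'etale cover of $\A^1_{\F_2}$, whose sign character is that of the equation $y^2+y=B$.
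\end{lemma}

\begin{proof}
Expand the Vandermonde determinant of the roots as $\theta_+-\theta_-$, where $\theta_+$ and $\theta_-$ collect the monomials indexed by even and odd permutations. These are the roots of a polynomial $Y^2-AY+C$ over $\ZZ[t]$ with $A^2-4C=1+4B$. Thus $A=1+2a$ with $a\in\ZZ[t]$, and $C=a^2+a-B$. Modulo $2$, the elements $\theta_\pm+a$ are the two roots of $y^2+y=B$, and a permutation exchanges them exactly when it is odd.
\end{proof}

\subsection{Groups of Lie type}\label{SLie}

A {\it simple group of Lie type in characteristic $p$} is a nonabelian simple group $S=\bG_0^\sigma/Z(\bG_0^\sigma)$, where $\bG_0$ is a simple simply connected algebraic group over $\overline{\F}_p$ and $\sigma$ is a Steinberg endomorphism. The derived groups of $B_2(2)$, $G_2(2)$, ${}^2F_4(2)$ and ${}^2G_2(3)$ are not of this form in their defining characteristic.

The next lemma uses restriction of scalars to turn field automorphisms into algebraic automorphisms.

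\begin{lemma}\label{Laut}
Let $N=S^r$, with $S$ simple of Lie type in characteristic $p$. There is a pinned split simply connected semisimple group $\bG$ over $\F_p$, with adjoint group $\Gad$, a Steinberg endomorphism $F$ of $\bG$ and $\Gad$ which is defined over $\F_p$ and preserves the tori $\bT$ and $\Tad$ of the pinning, and a finite group $\Gamma$ of pinned automorphisms commuting with $F$, such that:
\begin{enumerate}
\item $N$ is the image of $\bG^F$ in $\Gad^F$, and $\Aut(N)=\Gad^F\rtimes\Gamma$;
\item for some $\theta$ in the center of $\Gamma$, the $p$-th power automorphism of $\overline{\F}_p$ acts on $\bG^F$ and $\Gad^F$ as $\theta^{-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $\bG_0$ split and pinned over $\F_p$. For types $B_2$ and $F_4$ with $p=2$, and for type $G_2$ with $p=3$, let $\psi$ be the special isogeny and let $e=2$. Otherwise let $\psi$ be the Frobenius endomorphism and let $e=1$. In both cases $\psi^e$ is the Frobenius endomorphism. By \cite[Thm.\ 2.2.3]{GLS}, we can suppose $\sigma=\gamma\psi^m$ with $\gamma$ a pinned automorphism. By Steinberg's theorem \cite[Thms.\ 2.5.1 and 2.5.12]{GLS}, $\Aut(S)$ is the semidirect product of $(\bG_0)_{\rm ad}^\sigma$ and the group generated by $\psi$ and the pinned automorphisms commuting with $\gamma$. If $\gamma=1$, the latter group is the direct product of $\ZZ/m$ and the group of pinned automorphisms. If $\gamma\neq1$, it is cyclic of order $m|\gamma|$.

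Suppose $r=1$. Let $\bG=\bG_0^m$, let $c(g_1,\dots,g_m)=(\gamma g_m,g_1,\dots,g_{m-1})$, and let $F=c\psi$. The first projection identifies $\bG^F$ with $\bG_0^\sigma$, and likewise for the adjoint groups. On these fixed points, $c$ acts as $\psi^{-1}$. Let $\Gamma$ be generated by $c$ and by the pinned automorphisms of $\bG_0$ commuting with $\gamma$, acting diagonally. Comparing orders shows that $\Gamma$ maps isomorphically onto the complement described above. Take $\theta=c^e$. For general $r$, replace $\bG$ by $\bG^r$ and $\Gamma$ by $\Gamma\wr S_r$, with $F$ and $\theta$ acting diagonally.
\end{proof}

Write $g\mapsto\bar g$ for the map $\bG\to\Gad$. Let $Z$ be its kernel on geometric points, and let $O=Z/(F-1)Z$. By the Lang-Steinberg theorem, the map $\CL(h)=h^{-1}F(h)$ makes each of $\bG,\Gad,\bT,\Tad$ into a finite \'etale torsor over itself, under its group of $F$-fixed points. There are compatible exact sequences
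\begin{equation}\label{Eexact}
1\to Z^F\to\bG^F\to\Gad^F\xrightarrow{\delta}O\to1,\qquad
1\to Z^F\to\bT^F\to\Tad^F\xrightarrow{\delta}O\to1,
\end{equation}
where $\delta(\bar h)=\CL(h)$. In particular $\Out(N)=O\rtimes\Gamma$. The groups in the second sequence have order prime to $p$.

\section{Newton Polygons}\label{Snewton}

In this section $p=2$. We exhibit rational functions which are branched only at $\infty$ and whose sign character has conductor as small as possible. The wild inertia is studied through the Newton polygon for the differences of the roots, a technique applied to Abhyankar's trinomials in \cite[Section 3]{MP}.

\begin{notation}\label{Nphi}
For $n\geq 6$, let $\phi_n=x^4+\varepsilon\in\F_2(x)$, with $\varepsilon$ and $P$ as follows.
$$
\begin{array}{|l|l|l|}
\hline
n & \varepsilon & P\\ \hline
6 & x^{-2}(x+1) & x+1\\
\text{odd, } n\geq 7 & x^{-2}(x+1)^{6-n} & x+1\\
8 & x^{-2}(x^2+x+1)^{-1} & x^2+x+1\\
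\text{even, } n\geq 10 & x^{-2}(x+1)^{9-n}(x^3+x^2+1)^{-1} & x^4+x^2+x+1\\ \hline
\end{array}
$$
\end{notation}

In the last row, $P=(x+1)(x^3+x^2+1)$. In every row $\varepsilon/P$ is a square and $P'=1$. Hence $\phi_n'=\varepsilon/P$, which has no zero on the affine line. The function $\phi_n$ has degree $n$. It has a pole of order $4$ at $\infty$ and a pole of order $2$ at $0$, and its other poles have odd order. Therefore the cover $t=\phi_n(x)$ is \'etale over the affine $t$-line.

Let $E=\overline{\F}_2((1/t))$. Among the roots of $\phi_n(x)=t$ in a separable closure of $E$, four lie near $\infty$ and two lie near $0$. Call these the {\it large} and the {\it small} roots. Let $I\subset S_n$ be the Galois group of the equation over $E$, and let $I_1$ be its wild inertia subgroup. The remaining $n-6$ roots lie in tame extensions of $E$, so $I_1$ fixes them.

\begin{lemma}\label{Llarge}
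Each $\sigma\in I_1$ acts on the large roots either trivially or as a product of two disjoint transpositions.
\end{lemma}

\begin{proof}
Let $d$ be the order of vanishing of $\varepsilon$ at $\infty$, so $d=1$ if $n=6$ and $d=n-4$ otherwise. Then $\varepsilon'$ vanishes there to order $D=d+\deg P$. Fix a large root $x$, and normalize the valuation by $v(x)=-1$. For $v(z)>-1$, expanding $\varepsilon$ in powers of $1/x$ gives
$$
\phi_n(x+z)-\phi_n(x)=z^4+\sum_{j\geq1}b_jz^j,\qquad v(b_1)=D,\quad v(b_j)\geq d+j .
$$
The table shows that $d+2\geq 2D/3$. Thus the segment from $(1,D)$ to $(4,0)$ is an edge of the Newton polygon. It follows that the other three large roots $x'$ satisfy $v(x'-x)=D/3$. This holds for each choice of $x$.

If $\sigma$ fixes $x$, then $\sigma x'-x'=\sigma(x'-x)-(x'-x)$ has valuation greater than $D/3$. So $\sigma$ fixes every large root. If $z=\sigma x-x$ is nonzero, then $\sigma^2x-x=\sigma z+z=\sigma z-z$ has valuation greater than $D/3$. So $\sigma^2x=x$.
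\end{proof}

\begin{lemma}\label{Lsign}
The sign character of $I_1$ is the character of the equation $y^2+y=t$. The transposition of the two small roots belongs to $I_1$.
\end{lemma}

\begin{proof}
At $x=0$, both $\varepsilon$ and $\varepsilon'=\varepsilon/P$ have leading term $x^{-2}$. Hence $\phi_n\in x^{-2}+x^{-1}+\F_2[[x]]$. The equation $y^2+y=t$ is therefore solvable in $\overline{\F}_2((x))$, so the quadratic extension of $E$ generated by a small root is $E(y)$. The first claim now follows from Lemma \ref{Llarge}.

If $x$ is a large root, then $E(x)=\overline{\F}_2((1/x))$. Over this field, the equation $y^2+y=x^4+\varepsilon$ is equivalent to $y^2+y=x$, so it has no solution. Thus some $\sigma\in I$ fixes $x$ and moves $y$. After replacing $\sigma$ by an odd power, we can suppose $\sigma\in I_1$. By Lemma \ref{Llarge}, $\sigma$ moves only the two small roots.
\end{proof}

\section{Galois covers of the affine line}

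\begin{notation}\label{Nstep}
In this section, $G$ is a cyclic-by-quasi-$p$ group, $N\subset p(G)$ is a normal subgroup of $G$, and $H=G/N$. Thus $p(H)=p(G)/N$. We suppose that $H$ has a realization $\alpha$. A {\it lift} of $\alpha$ is a continuous homomorphism $\beta:\Pi\to G$ which reduces to $\alpha$.
\end{notation}

The goal is to find a realization of $G$ for several kinds of $N$.

\subsection{Pullbacks and lifts}

\begin{lemma}\label{Lpull}
Let $u=T^d$ with $p\nmid d$. Then $u^*\alpha$ is a realization of $H$. The same is true for $u=T^Q-T$, with $Q$ a power of $q$, provided that all positive upper jumps of $\alpha$ at $\infty$ exceed $1$.
\end{lemma}

\begin{proof}
Over $\kb$, the cover $u$ is Galois. In the first case, each of its nontrivial quotients is ramified at $0$. In the second case, each has upper jump $1$ at $\infty$. So $u$ has no nontrivial quotient in common with the cover defined by $\alpha|_{\Pb}$, and $(u^*\alpha)(\Pb)=p(H)$. The map to $H/p(H)$ factors through $\Gal(\kb/k)$ and is unchanged by pullback.
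\end{proof}

\begin{lemma}\label{Llift}
A lift $\beta$ is a realization of $G$ if $N\subset\beta(\Pb)$. When $N$ is perfect, it suffices that $N\subset\beta(\Pi)$. When $N$ is abelian, $N\cap\beta(\Pb)$ is normal in $G$.
\end{lemma}

\begin{proof}
The first claim is clear. The second holds because $\beta(\Pi)/\beta(\Pb)$ is cyclic. The third holds because $N\cap\beta(\Pb)$ is normalized by $N$ and by $\beta(\Pi)$.
\end{proof}

\subsection{Equivariant $A_n$-Galois covers}

\begin{theorem}\label{Tequiv}
Let $n\geq\max(5,p)$. There is a geometrically connected curve $W$ over $\F_p$, with an action of $S_n$, and a morphism $y:W\to\A^1_{\F_p}$ which is a finite \'etale $A_n$-torsor, such that odd permutations take $y$ to $1-y$.
\end{theorem}

\begin{proof}[Proof when $p=2$]
It suffices to find an \'etale cover of degree $n$ of the affine $t$-line over $\F_2$, with geometric monodromy group $S_n$, whose sign character is given by $y^2+y=t+c$ for some $c\in\F_2$. Then $W$ is its Galois closure.

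Let $n\geq6$ and consider $t=\phi_n(x)$. By Lemma \ref{Lsign}, the sign character and the character of $y^2+y=t$ differ by a character which is tame at $\infty$. This difference is geometrically trivial, so the sign character has the required form.

By Lemma \ref{Lsign}, the geometric monodromy group contains a transposition, so it remains to prove primitivity. Suppose $\phi_n=f\circ g$ with $\deg f,\deg g\geq2$. Both $f$ and $g$ are separable. A transposition preserves each block of size at least $2$, so $g$ takes the same value at the two small roots. This value lies in $E$. Hence $f$ is unramified at $g(0)$, and $g$ is ramified at $0$. Since $f$ is \'etale over the affine line, it has a pole of even order. Each preimage of this pole under $g$ is a pole of $\phi_n$ of even order, different from $0$. So the only preimage is $\infty$, and $\deg g=2$. A function of degree $2$ ramified at both $0$ and $\infty$ is a fractional linear function of $x^2$, which is inseparable. This is a contradiction.

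Let $n=5$. The discriminant of $x^5+ax^3+bx+1$ over $\ZZ[a,b]$ is
$$
3125+108a^5-900a^3b+2000ab^2+16a^4b^3-128a^2b^4+256b^5,
$$
which is congruent to $1+4(1+a^5+a^3b)$ modulo $8$. Put $a=t$ and $b=t^2+t$. By Lemma \ref{Lswan}, the cover
\begin{equation}\label{Efive}
x^5+tx^3+(t^2+t)x+1=0
\end{equation}
is \'etale, and its sign character is given by $y^2+y=t^4+1$, or equivalently by $y^2+y=t+1$. At $t=1$, the polynomial $x^5+x^3+1$ is irreducible over $\F_2$. At $t=\omega\in\F_4-\F_2$, the polynomial $x^5+\omega x^3+x+1$ has no root in $\F_4$. Its Frobenius element is odd because $\omega+1$ has trace $1$, and so has cycle type $(2,3)$. The arithmetic monodromy group contains a $5$-cycle and a transposition, and equals $S_5$. The geometric monodromy group is a normal subgroup containing an odd permutation, so it also equals $S_5$.
\end{proof}

For odd $p$, two-point covers with group $S_n$ are constructed in \cite{BEF,EP}. We need control of the tame inertia, so we give equations. The third one below is, up to changes of coordinates, the function in \cite[Section 3]{EP}.

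\begin{proof}[Proof when $p$ is odd]
We first find $\phi\in\F_p(x)$ of degree $n$, with geometric monodromy group $S_n$, which has exactly one finite branch point. This point will be $\F_p$-rational and tame, and an inertia generator will have a transposition as its $e$-th power, for some odd $e$ prime to $p$.

{\it Case 1: $p\nmid n$ and $n\geq p+2$.} Write $n-p=a+b$, where $b=2$ if $n\equiv1\bmod p$ and $b=1$ otherwise. Then $a\geq 1$ and $p\nmid ab(a+b)$. Let
$$
\phi=x^p+x^{-a}(x-1)^{-b},\qquad \phi'=-\frac{(a+b)x-a}{x^{a+1}(x-1)^{b+1}}.
$$
Apart from its poles, $\phi$ has a single ramification point, of index $2$. So $e=1$ works. Suppose $\phi=f\circ g$ with $\deg f,\deg g\geq2$. A ramification point of $f$ over the affine line would produce either two such points for $\phi$ or one of index at least $4$. So $f$ is \'etale over the affine line, and has a pole of order divisible by $p$. The poles of $\phi$ above it have orders divisible by $p$, with sum at least $2p$. This is impossible, since the pole orders of $\phi$ are $p$, $a$ and $b$.

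{\it Case 2: $p\mid n$.} Let $\phi=x^p+x^2$ if $n=p$, and let $\phi=x^{n-p}+x^2+(x-1)^{-p}$ otherwise. Then $\phi'=2x$ and again $e=1$ works. If $n=p$, the monodromy is primitive. Suppose $n>p$ and $\phi=f\circ g$ as before. If $f$ has two poles, then $g$ is totally ramified at $1$ and $\infty$ and has degree $p$, so it is inseparable. If $f$ has one pole, we can suppose it is a polynomial. Then $\deg f=p$ and $g$ has a simple pole at $1$. So $\phi'=f'(g)g'$ has a pole at $1$. Both conclusions are false.

{\it Case 3: $n=p+1$.} Here $p\geq5$. Let
$$
\phi=\frac{(x-1)^2(x-3)^{p-2}(x-4)}{x},\qquad \frac{\phi'}{\phi}=\frac{12}{x(x-1)(x-3)(x-4)}.
$$
The only finite branch point is $0$, with cycle type $(p-2,2,1)$. So $e=p-2$ works. The inertia group at $\infty$ contains a $p$-cycle, so the monodromy group is doubly transitive.

In each case the group is primitive and contains a transposition, so it is $S_n$. Move the finite branch point to $t=0$ and pull back the Galois closure by $t=s^e$. The geometric Galois group is still $S_n$, since $S_n$ has no nontrivial quotient of odd order. By Abhyankar's Lemma, the inertia group at $s=0$ is now generated by a transposition. The fixed field of $A_n$ is a quadratic extension of $\F_p(s)$, ramified at $0$ and unramified outside $\{0,\infty\}$. It therefore equals $\F_p(\sqrt{cs})$ for some $c\in\F_p^*$. Put $y=1/2+\sqrt{cs}$. The inertia groups at $s=0$ meet $A_n$ trivially, so the resulting $A_n$-Galois cover $W$ of the affine $y$-line is \'etale.
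\end{proof}

\subsection{Alternating kernels}

\begin{theorem}\label{Talt}
In Notation \ref{Nstep}, suppose $N=A_n^r$ with $n\geq\max(5,p)$, and suppose $G$ acts on $N$ through $S_n\wr S_r$. Then $\alpha$ lifts to a realization of $G$.
\end{theorem}

\begin{proof}
Let $V\to\A^1_k$ be the connected $H$-torsor defined by $\alpha$, and let $W$ be the curve of Theorem \ref{Tequiv}, regarded over $k$. The homomorphism $G\to S_n\wr S_r$ is the identity on $N$, and gives an action of $G$ on $W^r$. The induced action of $H$ on $W^r/N=\A^r$ is by affine linear maps. If $f:V\to\A^r$ is $H$-equivariant, then $G$ acts diagonally on
$$
Y_f=V\times_{\A^r}W^r.
$$
This is an \'etale $N$-torsor over $V$. Hence it is a $G$-torsor over $\A^1_k$, and it defines a lift of $\alpha$. By Lemma \ref{Llift}, it suffices to choose $f$ so that $Y_f$ is connected.

The equivariant maps $f$ are the sections of $(V\times\A^r)/H\to\A^1_k$. This is a torsor under a vector bundle. As the base is affine, it has sections, and their values at finitely many closed points can be prescribed by the Chinese Remainder Theorem.

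Since $W^r$ is geometrically connected, the Chebotarev density theorem shows that, for every sufficiently large finite extension $\kappa$ of $k$, each conjugacy class of $N$ is the Frobenius class of a point of $\A^r(\kappa)$. Also, infinitely many closed points of $\A^1_k$ split completely in $V$. For each conjugacy class $C$ of $N$, choose such a point $x_C$ of large degree, all distinct. Choose a point $v_C\in V$ above $x_C$, and a point $w_C\in\A^r(\kappa(x_C))$ with Frobenius class $C$. There is an equivariant $f$ with $f(v_C)=w_C$ for all $C$. The monodromy group of $Y_f\to V$ then meets every conjugacy class of $N$, so it equals $N$.
\end{proof}

\subsection{Kernels of Lie type}

The difficulty here is that $\Aut(N)\to\Out(N)$ need not split, so even the existence of a lift is not evident. We construct one over $K$ using the tori, and then correct it by a point of the simply connected group. The two-term complex in the proof is modelled on Borovoi's abelian Galois cohomology \cite{Bor}.

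\begin{theorem}\label{Tlie}
In Notation \ref{Nstep}, suppose $N=S^r$ with $S$ simple of Lie type in characteristic $p$. Then, for some $d$ prime to $p$, the pullback of $\alpha$ by $T^d$ lifts to a realization of $G$.
\end{theorem}

\begin{proof}
Use the notation of Section \ref{SLie}. Since $N$ has trivial center, $G=H\times_{\Out(N)}\Aut(N)$. Write the composition $\Pi\to H\to O\rtimes\Gamma$ as $\tau\mapsto\xi(\tau)\rho(\tau)$. Then $\rho:\Pi\to\Gamma$ is a homomorphism and $\xi$ is a cocycle for the action of $\Pi$ on $O$ through $\rho$. A lift of $\alpha$ is the same as a cocycle $a:\Pi\to\Gad^F$, for the action through $\rho$, with $\delta\circ a=\xi$. As $\delta$ is surjective, it is enough to have this equality in $H^1(\Pi,O)$.

\medskip\noindent{\it Step 1: Twisting.}
An element $\tau\in\Pi$ acts on $\overline{\F}_p$ as the $\nu(\tau)$-th power of the $p$-th power map, with $\nu(\tau)\in\widehat{\ZZ}$. Twist $\bG,\Gad,\bT,\Tad$ by the homomorphism $\tau\mapsto\rho(\tau)\theta^{\nu(\tau)}$. This produces smooth group schemes over $\A^1_k$, for which we keep the same names. They still carry $F$ and the finite \'etale maps $\CL$. By Lemma \ref{Laut}(2), $\Pi$ acts on their groups of $F$-fixed points through $\rho$.

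Since $\Gamma$ preserves the pinning, $\bG$ is quasi-split over $K$. Also $\Gamma$ permutes the simple coroots and the fundamental coweights. So over $K$ each of $\bT$ and $\Tad$ is the Weil restriction of $\mathbb{G}_m$ from a finite \'etale $K$-algebra $L$.

For a field $E\supset K$ and a point $g\in\Gad(E)$, let $[g]\in H^1(E,\Gad^F)$ be the class of the torsor $\CL^{-1}(g)$. It is represented by $\tau\mapsto h\,\tau(h)^{-1}$, where $\CL(h)=g$. We have
\begin{equation}\label{Egauge}
[b^{-1}gF(b)]=[g]\quad\text{for } b\in\Gad(E).
\end{equation}
We use the same notation for the other three groups. By Hilbert's Theorem 90, the homomorphisms $\bT(E)\to H^1(E,\bT^F)$ and $\Tad(E)\to H^1(E,\Tad^F)$ are surjective, and $H^2(E,\bT^F)$ injects into $H^2(E,\bT)=\Br(L\otimes_KE)$.

\medskip\noindent{\it Step 2: A solution over $K$.}
Let $C$ be the complex $[\bT^F\to\Tad^F]$ of sheaves on $\A^1_k$, placed in degrees $-1$ and $0$. By (\ref{Eexact}), over any scheme mapping to $\A^1_k$ there are exact sequences
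\begin{gather}
H^1(\bT^F)\to H^1(\Tad^F)\to\mathbb{H}^1(C)\to H^2(\bT^F),\label{Elong}\\
\mathbb{H}^1(C)\to H^1(O)\to H^3(Z^F).\notag
\end{gather}
Since $H^3(\A^1_k,Z^F)=0$, the class of $\xi$ is the image of some $\eta\in\mathbb{H}^1(\A^1_k,C)$.

Consider the image of $\eta$ in $H^2(K,\bT^F)\subset\Br(L)$. It is killed by $|\bT^F|$, which is prime to $p$. It vanishes at the places above any closed point $x$ of $\A^1_k$, because
\begin{equation}\label{Elocal}
H^2(\CO_x,\bT^F)=H^2(\kappa(x),\bT^F)=0.
\end{equation}
Choose $d$ prime to $p$ and so divisible that adjoining $T^{1/d}$ has ramification index divisible by $|\bT^F|$ at each place of $L$ above $\infty$. After pullback by $T^d$, all local invariants of the Brauer class vanish, and hence the class vanishes. By Lemma \ref{Lpull}, we can replace $\alpha$, the twisted groups and $\eta$ by their pullbacks. Then (\ref{Elong}) gives a point $t\in\Tad(K)$ such that $[t]$ maps to $\eta|_K$. In particular $\delta[t]=\xi|_K$.

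We claim that
\begin{equation}\label{Edelta}
\delta[\bar gt]=\xi|_K\quad\text{for every } g\in\bG(K).
\end{equation}
Over an algebraic closure of $K$, choose a point $\tilde t$ of $\bG$ above $t$, and a point $h$ of $\bG$ with $\CL(h)=g\tilde t$. The class $[\bar gt]$ is represented by the image of $h\,\tau(h)^{-1}$. As $\tilde t\,\tau(\tilde t)^{-1}$ is central,
$$
\CL\bigl(h\,\tau(h)^{-1}\bigr)=\tau(h)\,g\,\tilde t\,\tau(\tilde t)^{-1}g^{-1}\tau(h)^{-1}=\tilde t\,\tau(\tilde t)^{-1}.
$$
The right side does not depend on $g$, which proves (\ref{Edelta}).

\medskip\noindent{\it Step 3: Local choices.}
Let $\Sigma$ be the finite set of closed points $x\in\A^1_k$ with $t\notin\Tad(\CO_x)$, and let $x\in\Sigma$. By (\ref{Elong}) and (\ref{Elocal}), the restriction of $\eta$ to $\CO_x$ comes from a class $\lambda\in H^1(\CO_x,\Tad^F)$. Over $K_x$, the classes $\lambda$ and $[t]$ have the same image in $\mathbb{H}^1(C)$. Their difference therefore comes from $H^1(K_x,\bT^F)$, and so from a point $g_x\in\bT(K_x)$. Thus $[\bar g_xt]=\lambda$ is unramified.

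Next we make choices that force the image to be large. Fix a finite Galois extension $K'/K$ over which $\alpha$ is trivial and $t=\CL(s)$ for some $s\in\Tad(K')$. Over $K'$, the group $\bG^F$ is constant. The adjoint group acts on $\bG$ by conjugation. Since $\bar gt=s^{-1}(s\bar gs^{-1})F(s)$, equation (\ref{Egauge}) shows that, for $E\supset K'$ and $g\in\bG(E)$,
\begin{equation}\label{Esplit}
[\bar gt]\ \text{ is the image of }\ [sgs^{-1}]\in H^1(E,\bG^F).
\end{equation}
For each $w\in\bG^F$, choose a closed point $x=x_w\notin\Sigma$ which splits completely in $K'$, together with an embedding $K'\to K_x$. Take these points distinct. By Lang's theorem, $H^1(\kappa(x),\bG)$ is trivial. So there is a point of $\bG(\kappa(x))$ whose fibre under $\CL$ has Frobenius element $w$. Lift it to $g'\in\bG(\CO_x)$ and put $g_x=s^{-1}g's\in\bG(K_x)$. Then $[sg_xs^{-1}]$ is unramified, with Frobenius class that of $w$. By (\ref{Esplit}), $[\bar g_xt]$ is also unramified.

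\medskip\noindent{\it Step 4: Approximation.}
The group $\bG$ is simply connected and quasi-split, so each of its $K$-simple factors is isotropic at $\infty$. By the strong approximation theorem \cite[Thm.\ A]{Pra}, $\bG(K)$ is dense in the restricted product of the groups $\bG(K_x)$ over the closed points $x\in\A^1_k$. Choose $g\in\bG(K)$ which is close to $g_x$ at the finitely many points of Step 3, and which lies in $\bG(\CO_x)$ at all other $x$.

The fibres of a finite \'etale torsor over nearby $K_x$-points are isomorphic. So $g$ has the properties of $g_x$ at each point of Step 3. At every other $x$, the point $\bar gt$ is integral, so $[\bar gt]$ is unramified. Hence $[\bar gt]$ is represented by a cocycle on $\Pi$. By (\ref{Edelta}) and the injectivity of $H^1(\Pi,O)\to H^1(K,O)$, we obtain a lift $\beta$ of $\alpha$.

Over $K'$, the $\bG^F$-torsor $\CL^{-1}(sgs^{-1})$ has every conjugacy class as a Frobenius class. Its monodromy group is therefore $\bG^F$. By (\ref{Esplit}), $\beta$ maps the absolute Galois group of $K'$ onto $N$. Lemma \ref{Llift} completes the proof.
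\end{proof}

\subsection{Abelian kernels}

The results in this section are arithmetic versions of Serre's construction over $\kb$ \cite{Serre90}. The first one follows his argument closely.

\begin{proposition}\label{Pab}
In Notation \ref{Nstep}, suppose that either $N$ is a $p$-group, or $N$ has order prime to $p$ and is centralized by $p(G)$. Then $\alpha$ lifts to a realization of $G$.
\end{proposition}

\begin{proof}
In the second case, $\Pb$ acts trivially on $N$. So $H^1(\A^1_{\kb},N)=0$, which gives $H^2(\A^1_k,N)=0$, and a lift $\beta$ exists. Then $p(G)=N\beta(\Pb)$ with $N$ central. Thus $\beta(\Pb)$ is normal of index prime to $p$ in $p(G)$, and so equals $p(G)$.

In the first case, we can suppose by induction that $N$ is a minimal normal subgroup, hence an $\F_p$-vector space. Let $B$ be the coordinate ring of the $H$-torsor, and let $D=(N\otimes_{\F_p}B)^H$. This is a nonzero free $k[T]$-module. The Frobenius map of $B$ induces a map $\Phi$ on $D$, given in a basis by $\Phi(v)=Av^{(p)}$ with $\det A\neq0$. The Artin-Schreier sequence shows that $H^2(\A^1_k,N)=0$ and $H^1(\Pi,N)=D/(1-\Phi)D$. There is a constant $c$ such that $\deg(1-\Phi)v\geq p\deg v-c$ whenever $\deg v$ is large. Counting vectors of bounded degree shows that $H^1(\Pi,N)$ is infinite. So $\alpha$ has infinitely many lifts.

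If a lift $\beta$ is not a realization, then $N\cap\beta(\Pb)=1$ by Lemma \ref{Llift}. In that case $\beta|_{\Pb}$ factors through $\alpha|_{\Pb}$. Since $\Pi/\Pb$ is procyclic, only finitely many lifts have this property.
\end{proof}

For other abelian kernels, it is not enough to produce geometric cohomology classes, since they must be fixed by Frobenius. We find such classes by applying the Chebotarev density theorem to a family of Artin-Schreier twists, which is a form of Deligne's Fourier transform.

\begin{proposition}\label{Psplit}
In Notation \ref{Nstep}, suppose $N$ is abelian of order prime to $p$ and $G=N\rtimes H$. Then $G$ has a realization.
\end{proposition}

\begin{proof}
By Lemma \ref{Lpull}, we can suppose that all positive upper jumps of $\alpha$ exceed $1$. Let $M_1,\dots,M_j$ be the quotients of $N$ by its maximal $H$-submodules. The group $p(H)$ acts nontrivially on each $M_i$. Otherwise $M_i\times p(H)$ would be a quotient of the quasi-$p$ group $p(G)$. Hence $M_i$ is wildly ramified at $\infty$, and all its nonzero breaks exceed $1$.

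For $b\in\kb^*$, let $C_b\to\A^1$ be the cyclic cover $T=bz^p-z$ of degree $p$. If $M$ is a quotient of $N$, then averaging over the Galois group of this cover gives a decomposition
$$
H^1(C_{b,\kb},M)=U_0(M)\oplus U_b(M),\qquad U_0(M)=H^1(\A^1_{\kb},M),
$$
which is functorial in $M$. Here $U_b(M_i)$ is the first cohomology group of the tensor product of $M_i$ with a sheaf of rank $p-1$ whose breaks all equal $1$. Every break of this tensor product is at least $1$, and some break exceeds $1$. So $U_b(M_i)\neq0$ by (\ref{GOS}). The map $U_b(N)\to U_b(M_i)$ is surjective, because $H^2$ vanishes on an affine curve over $\kb$.

By generic base change \cite[Th.\ finitude, 1.9]{Del}, the groups $H^1(C_{b,\kb},N)$ are the stalks of a finite locally constant sheaf on a dense open subset of the $b$-line over $k$. By the Chebotarev density theorem, there are $b_1,\dots,b_j\in\kb^*$, pairwise not conjugate over $k$, such that $\Gal(\kb/k(b_i))$ acts trivially on $U_{b_i}(N)$. Choose $\zeta_i\in U_{b_i}(N)$ with nonzero image in $U_{b_i}(M_i)$.

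Choose a power $Q=p^m$ of $q$ such that each $b_i$ lies in $(\F_Q^*)^{p-1}$, and let $u=T^Q-T$. The quotients of degree $p$ of the cover $T=X^Q-X$ are the curves $C_b$ with $b=a^{p-1}$ and $a\in\F_Q^*$. The quotient map is $z=\sum_{i=0}^{m-1}a^{p^i-1}X^{p^i}$, which is defined over $k(b)$. Decomposing under the translation action of $\F_Q$ gives
$$
H^1(\A^1_{\kb},u^*M)=U_0(M)\oplus\bigoplus_{b\in(\F_Q^*)^{p-1}}U_b(M),
$$
and $\Gal(\kb/k)$ permutes the summands as it permutes the elements $b$.

Let $\zeta$ be the sum of the distinct Galois conjugates of $\zeta_1,\dots,\zeta_j$. It is invariant, and its component in $U_{b_i}(N)$ is $\zeta_i$. By Section \ref{Scoh}, $\zeta$ extends to $\Pi$. So it defines a lift $\beta:\Pi\to N\rtimes H$ of $u^*\alpha$, which is a realization of $H$ by Lemma \ref{Lpull}. Suppose the submodule $N\cap\beta(\Pb)$ has trivial image in some $M_i$. Then the image of $\zeta$ in $H^1(\A^1_{\kb},u^*M_i)$ is inflated from $p(H)$, so it lies in $U_0(M_i)$. This contradicts the choice of $\zeta_i$. Hence $N\subset\beta(\Pb)$.
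\end{proof}

\section{Applications}

\subsection{Cases of the Affine Arithmetical Conjecture}

\begin{theorem}\label{main}
Let $G$ be cyclic-by-quasi-$p$. Suppose there are normal subgroups $1=N_0\subset N_1\subset\dots\subset N_j=p(G)$ of $G$ such that each factor $N_i/N_{i-1}$ is one of the following:
\begin{enumerate}
\item $A_n^r$ with $n\geq\max(5,p)$, on which $G$ acts through $S_n\wr S_r$;
\item a power of a simple group of Lie type in characteristic $p$;
\item a $p$-group;
\item an abelian group of order prime to $p$ which is centralized by $p(G)$ or has a complement in $G/N_{i-1}$.
\end{enumerate}
Then, for every power $q$ of $p$, there is a connected \'etale $G$-Galois cover of $\A^1_{\F_q}$ with geometric monodromy group $p(G)$.
\end{theorem}

\begin{proof}
The cyclic group $G/N_j$ has order prime to $p$, and a constant field extension gives a realization of it. If $G/N_i$ has a realization, then so does $G/N_{i-1}$, by Theorem \ref{Talt}, Theorem \ref{Tlie}, Proposition \ref{Pab} or Proposition \ref{Psplit}. The result follows by descending induction on $i$.
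\end{proof}

\begin{proof}[Proof of Theorem \ref{Tintro}]
Take a chief series of $G$ through $p(G)$. Each factor below $p(G)$ is a power of a composition factor of $p(G)$, so it has type (1), (2) or (3). The condition on the action in (1) is automatic when $n\neq6$.
\end{proof}

\subsection{Alternating groups and almost simple groups}

\begin{corollary}\label{Calt}
Conjecture \ref{AAC} is true for $A_n$ and $S_n$, for every $n$ and every $p$.
\end{corollary}

\begin{proof}
If $n<p$, then $p(G)=1$ and the conjecture concerns only cyclic groups. If $n\geq\max(5,p)$, including $n=6$, apply Theorem \ref{main} to the series $1\subset A_n\subset p(G)$. If $p\leq n\leq4$, then each chief factor below $p(G)$ is a $p$-group or is abelian with a complement, and the theorem applies again.
\end{proof}

For odd $p$, this is the theorem of \cite{BEF,EP}. The new cases are those with $p=2$.

\begin{corollary}\label{Clie}
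Let $S$ be a simple group of Lie type in characteristic $p$. Then Conjecture \ref{AAC} is true for every cyclic-by-quasi-$p$ group $G$ with $S\subset G\subset\Aut(S)$.
\end{corollary}

\begin{proof}
Let $A=G/S\subset O\rtimes\Gamma$, and let $P$ be a Sylow $p$-subgroup of $A$. The group $\Gamma$ is abelian, except for untwisted type $D_4$, where it is $\ZZ/m\times S_3$. So $\Gamma$ has a normal Sylow $p$-subgroup unless $p=2$ and $S$ has this type, and in that case $O=1$. Let $M_0$ be the subgroup of elements of odd order of $A$ in this exceptional case, and let $M_0=A\cap O$ otherwise. Then $M_0$ is an abelian normal subgroup of order prime to $p$, and $M_0P$ is normal in $A$.

Let $M=[M_0,P]$. By coprime action, $M_0=M\times C_{M_0}(P)$. We have $p(A)=MP$, so $M=M_0\cap p(A)$ is normal in $A$. The Frattini argument gives $A=MN_A(P)$, and $M\cap N_A(P)=C_M(P)=1$. Thus $M$ has a complement in $A$. Theorem \ref{main} applies to the series with factors $S$, $M$ and $P$.
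\end{proof}

\begin{example}
Let $n\geq6$ and let $\phi_n$ be as in Notation \ref{Nphi}. By the proof of Theorem \ref{Tequiv}, both equations $\phi_n(x)=T^2+T$ and $\phi_n(x)=T^2+T+1$ define \'etale covers of $\A^1_{\F_2}$ with geometric monodromy group $A_n$. Exactly one of them has Galois group $A_n$ over $\F_2(T)$. For $A_5$, substitute $t=T^2+T+1$ in (\ref{Efive}).
\end{example}

\begin{example}
Theorem \ref{main} applies to every perfect central extension of a simple group of Lie type in characteristic $p$, or of $A_n$ with $n\geq\max(5,p)$. It also applies to all iterated wreath products of these simple groups. For instance, $\A^1_{\F_2}$ has geometrically connected \'etale covers with groups $6.A_7$ and $E_8(8)\wr A_{11}$.
\end{example}

\begin{thebibliography}{99}

\bibitem{Ab57} S.\ S.\ Abhyankar. Coverings of algebraic curves. {\it Amer.\ J.\ Math.}, 79:825--856, 1957.

\bibitem{Ab92} S.\ S.\ Abhyankar. Galois theory on the line in nonzero characteristic. {\it Bull.\ Amer.\ Math.\ Soc.}, 27:68--133, 1992.

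\bibitem{Ab01} S.\ S.\ Abhyankar. Resolution of singularities and modular Galois theory. {\it Bull.\ Amer.\ Math.\ Soc.}, 38:131--169, 2001.

\bibitem{AOS} S.\ S.\ Abhyankar, J.\ Ou and A.\ Sathaye. Alternating group coverings of the affine line for characteristic two. {\it Discrete Math.}, 133:25--46, 1994.

\bibitem{AM} M.\ Albert and A.\ Maier. Additive polynomials for finite groups of Lie type. arXiv:0906.1380.

\bibitem{BEF} L.\ Bary-Soroker, A.\ Entin and A.\ Fehm. The minimal ramification problem for rational function fields over finite fields. arXiv:2106.09126.

\bibitem{Bor} M.\ Borovoi. Abelian Galois cohomology of reductive groups. {\it Mem.\ Amer.\ Math.\ Soc.}, 132(626), 1998.

\bibitem{Brink} D.\ Brink. On alternating and symmetric groups as Galois groups. {\it Israel J.\ Math.}, 142:47--60, 2004.

\bibitem{Del} P.\ Deligne. {\it Cohomologie \'etale (SGA $4\frac12$)}. Lecture Notes in Math.\ 569. Springer, 1977.

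\bibitem{EP} A.\ Entin and N.\ Pirani. Abhyankar's affine arithmetic conjecture for the symmetric and alternating groups. arXiv:2205.03879.

\bibitem{Fried} S.\ Fried. On two problems concerning GAR-realizations of alternating groups. arXiv:2612.28342.

\bibitem{GLS} D.\ Gorenstein, R.\ Lyons and R.\ Solomon. {\it The classification of the finite simple groups, Number 3}. Amer.\ Math.\ Soc., 1998.

\bibitem{Har} D.\ Harbater. Abhyankar's conjecture on Galois groups over curves. {\it Invent.\ Math.}, 117:1--25, 1994.

\bibitem{HOPS} D.\ Harbater, A.\ Obus, R.\ Pries and K.\ Stevenson. Abhyankar's conjectures in Galois theory: current status and future directions. {\it Bull.\ Amer.\ Math.\ Soc.}, 55:239--287, 2018.

\bibitem{Katz} N.\ M.\ Katz. {\it Gauss sums, Kloosterman sums, and monodromy groups}. Ann.\ of Math.\ Studies 116. Princeton Univ.\ Press, 1988.

\bibitem{MM} G.\ Malle and B.\ H.\ Matzat. {\it Inverse Galois theory}. Springer, 1999.

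\bibitem{MP} J.\ Muskat and R.\ Pries. Alternating group covers of the affine line. {\it Israel J.\ Math.}, 187:117--139, 2012.

\bibitem{Nori} M.\ V.\ Nori. Unramified coverings of the affine line in positive characteristic. In {\it Algebraic geometry and its applications}, pages 209--212. Springer, 1994.

\bibitem{Pop} F.\ Pop. \'Etale Galois covers of affine smooth curves. {\it Invent.\ Math.}, 120:555--578, 1995.

\bibitem{Pra} G.\ Prasad. Strong approximation for semi-simple groups over function fields. {\it Ann.\ of Math.}, 105:553--572, 1977.

\bibitem{Ray} M.\ Raynaud. Rev\^etements de la droite affine en caract\'eristique $p>0$ et conjecture d'Abhyankar. {\it Invent.\ Math.}, 116:425--462, 1994.

\bibitem{SerreLF} J.-P.\ Serre. {\it Local fields}. Springer, 1979.

\bibitem{Serre90} J.-P.\ Serre. Construction de rev\^etements \'etales de la droite affine en caract\'eristique $p$. {\it C.\ R.\ Acad.\ Sci.\ Paris S\'er.\ I Math.}, 311:341--346, 1990.

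\bibitem{Sti} D.\ Stichel. Finite groups of Lie type as Galois groups over $\F_p(t)$. {\it J.\ Commut.\ Algebra}, 6(4), 2014.

\bibitem{Swan} R.\ G.\ Swan. Factorization of polynomials over finite fields. {\it Pacific J.\ Math.}, 12:1099--1106, 1962.

\bibitem{Wie} H.\ Wielandt. {\it Finite permutation groups}. Academic Press, 1964.

\end{thebibliography}

\end{document}
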